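\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{Theorem}\textbf{\theTheorem.}\ }

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
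\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Dol}{Dol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Derived Lagrangian intersections and generic vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a projective Lagrangian, carrying a flat unitary line bundle, move in a holomorphic symplectic manifold, and intersect it with a fixed Lagrangian. We prove that the cohomology of the derived intersection, twisted by half-densities, jumps only along loci that are linear in period coordinates. Their branches are smooth integrable subsystems of the Donagi--Markman system, and are hyperk\"ahler for its semi-flat metric. The intersections may have arbitrary singularities. For cotangent bundles this is the linearity theorem of Green--Lazarsfeld, Arapura and Simpson.

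We deduce a generic vanishing theorem for every smooth projective Lagrangian fibration. It shows that the Fourier--Mukai transform of the sheaf of half-densities on a smooth Lagrangian is a perverse coherent sheaf. All the jump loci of this transform are hyperk\"ahler, in agreement with the prediction of Kapustin and Witten.
\end{abstract}

\section*{Introduction}

The cohomology of a Higgs line bundle can jump only along linear subvarieties. This is the content of the following theorem of Green--Lazarsfeld~\cite{GL}, Arapura~\cite{Ara} and Simpson~\cite{Sim}.

\begin{Theorem}\label{GL}
Let $X$ be a complex projective manifold. For all $i$ and $m$, the set of pairs $(\chi,\theta)\in \Pic^0(X)\times H^0(X,\Omega^1_X)$ such that
\[ \dim H^i\bigl(X,(\Omega_X^\bullet\otimes\chi,\ \theta\wedge)\bigr)\ge m \]
is a finite union of torsion translates of subgroups $\Pic^0(A)\times H^0(A,\Omega^1_A)$, where $A$ is a quotient of the Albanese variety of $X$.
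\end{Theorem}

\para
Arinkin, C\u ald\u araru and Hablicsek~\cite{ACH} read complexes of this kind as derived intersections of the zero section of $T^*X$ with the graph of a one-form. In their approach, the theorems of Deligne--Illusie and Barannikov--Kontsevich compare such an intersection with a noncommutative version of it. From this point of view Theorem~\ref{GL} is a statement about two Lagrangians in $T^*X$, one of which moves through all its deformations.

This raises the question of whether the cotangent bundle plays any role. In a general symplectic manifold the deformations of a Lagrangian do not form a vector space, its Hodge structure varies, and there is no scaling action. The purpose of this paper is to show that the theorem holds nevertheless.

\para\label{setup}
\textbf{Families of Lagrangians.}
Let $(S,\omega)$ be a holomorphic symplectic manifold of dimension $2n$. A \emph{Lagrangian} will mean a closed complex Lagrangian submanifold. It is \emph{oriented} if a square root of its canonical bundle has been chosen. We fix an oriented Lagrangian $L$, not necessarily compact, and regard $\cL=K_L^{1/2}$ as a coherent sheaf on $S$.

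Let $\cM\subset B\times S$ be a family of connected Lagrangians $M_b$, smooth and projective over a connected complex manifold $B$, with a square root of $K_{\cM/B}$. We assume that the family is \emph{complete}: the Kodaira--Spencer maps
\[ T_bB\longrightarrow H^0(M_b,N_{M_b/S})=H^0(M_b,\Omega^1_{M_b}) \]
are isomorphisms. Compact K\"ahler Lagrangians are unobstructed~\cite{Voi,DM}, so if $S$ is quasi-projective then every connected compact oriented Lagrangian belongs to such a family.

The relative Picard variety $P=\Pic^0(\cM/B)$ is the integrable system of Donagi and Markman~\cite{DM}. Its points are pairs $p=(b,\chi)$, where $\chi$ is a unitary character of the lattice $\Lambda=H_1(M_b,\Z)/\text{torsion}$. Put
\[ \xi_p=K_{M_b}^{1/2}\otimes\chi^{-1},\qquad e^i(p)=\dim\Ext^{n+i}_S(\xi_p,\cL),\qquad \Sigma^i_m=\{p\in P: e^i(p)\ge m\}. \]
The \emph{jump loci} $\Sigma^i_m$ are closed analytic subsets of $P$.

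Locally on $B$ the lattice $\Lambda$ is constant. Integrating $\omega$ along $\gamma\in\Lambda$ gives a closed holomorphic one-form $dz_\gamma$ on $B$, whose value on $\theta\in T_bB$ is $\int_\gamma\theta$. The functions $z_\gamma$ are the \emph{periods} of the family. Our main result is the following.

\begin{Theorem}\label{main}
Let $b_0\in B$, and normalize the periods to vanish at $b_0$. Over a neighborhood of $b_0$, each $\Sigma^i_m$ is a finite union of sets
\[ Y(\Gamma,a)=\bigl\{(b,\chi):\ z_\gamma(b)=0\ \text{ and }\ \chi(\gamma)=a(\gamma)\ \text{ for all }\gamma\in\Gamma\bigr\}, \]
where $\Gamma\subset\Lambda$ is a primitive sublattice and $a$ is a character of $\Gamma$ of finite order.

Each $Y(\Gamma,a)$ that occurs is a complex submanifold of $P$ of codimension $\rk\Gamma$. Its image in $B$ is a complex submanifold of codimension $\frac12\rk\Gamma$, over which $Y(\Gamma,a)$ is a torsion translate of a family of abelian subvarieties.
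\end{Theorem}

\para\label{hk}
\textbf{Remark.}
The equations are overdetermined: $\rk\Gamma$ periods vanish on a locus of half that codimension. Thus the theorem includes an existence statement. A $d$-dimensional component of the jump locus in a \emph{single} fiber of $P$ always moves in a $d$-dimensional family.

The map $(b,\chi)\mapsto\chi\cdot\exp(\re z(b))$ is a local diffeomorphism from $P$ to $\Hom(\Lambda,\C^\times)$. It gives $P$ a second complex structure, which together with the first belongs to the semi-flat hyperk\"ahler structure of~\cite{Hit}. We will see that $Y(\Gamma,a)$ is the preimage of a translated subtorus. It is therefore complex for both structures, and so it is a hyperk\"ahler submanifold.

\para
\textbf{Integrable systems.}
The fibers of a smooth projective Lagrangian fibration $\pi:S\to B$ form a complete family. They are abelian varieties, which we orient by their structure sheaves, and $P$ is the dual fibration. In this case Theorem~\ref{main} gives a generic vanishing theorem.

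\begin{Theorem}\label{GV}
Let $\pi:S\to B$ be a smooth projective Lagrangian fibration, and let $L\subset S$ be an oriented Lagrangian. Then
\[ \codim\Sigma^i_1\ge 2|i|\qquad\text{for all } i. \]
If $\pi$ is generically finite on every component of $L$, then $\codim \Sigma^i_1\ge 2|i|+2$ for $i\ne0$.
\end{Theorem}

\begin{Corollary}\label{FM}
Assume in addition that $\pi$ is an abelian scheme and that $L$ and $\cL$ are algebraic. Let $E$ be the Fourier--Mukai transform of $\cL$.
\begin{itemize}
\item[(1)] $E$ and its derived dual satisfy $\codim\Supp\cH^i\ge 2i$ for all $i$. Thus $E$ is a perverse coherent sheaf in the sense of~\cite{PS}.
\item[(2)] The loci where the derived fibers of $E$ jump have the form described in Theorem~\ref{main}.
\item[(3)] If $\pi$ is generically finite on every component of $L$, then $E$ is a vector bundle outside a set of codimension at least four, and $\cH^0(E)$ is reflexive. Moreover, $E$ is determined by its restriction over the open set of $B$ where $L$ is finite.
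\end{itemize}
\end{Corollary}

\para
\textbf{Earlier work.}
Kapustin and Witten~\cite{KW} predicted that duality of Hitchin systems takes complex Lagrangian branes to hyperholomorphic ones. Hitchin (in the $\C^\times$-invariant case) and Kamenova--Verbitsky showed that $\pi(L)$ is generically special K\"ahler, see~\cite{KV}. Horn and Schwab~\cite{HS} computed the support of the fiberwise transform for Lagrangians that do not dominate the Hitchin base. Those results concern the general fibers of $L\to\pi(L)$. Theorem~\ref{main} also treats the places where the intersection has excess dimension or is not reduced.

For the constant fibration $T^*A\to H^0(A,\Omega^1_A)$ and sheaves coming from Hodge modules on an abelian variety $A$, results like Corollary~\ref{FM} are due to Popa and Schnell~\cite{PS}; see also Yun~\cite{Yun}.

We prove nothing about singular fibers of $\pi$, and we do not construct a hyperholomorphic connection on $E$. The word hyperk\"ahler always refers to the semi-flat metric.

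\para
\textbf{Half-densities and Hodge modules.}
An intersection of oriented Lagrangians $L$, $M$ carries a perverse sheaf of vanishing cycles $\cP_{L,M}$, constructed in~\cite{BBDJS,Bus}. The next theorem links it to coherent sheaves. It refines Behrend's description~\cite{Beh} of the normal cone of such an intersection as a characteristic cycle.

\begin{Theorem}\label{cone}
Let $M$ be a projective oriented Lagrangian with ideal $I$. There exist a graded-polarizable mixed Hodge module $\Phi$ on $M$, with underlying perverse sheaf $\cP_{L,M}$, and a decreasing filtration of $\cL$ by coherent subsheaves $V^\alpha$, indexed by $\frac1N\Z$ for some $N$, such that
\begin{itemize}
\item[(1)] $V^0=\cL$ and $IV^\alpha\subset V^{\alpha+1}$, with equality for $\alpha\gg0$;
\item[(2)] $\gr_V\cL\cong\gr^F\Phi\otimes K_M^{1/2}$ as modules over $\gr_I\cO_S=\Sym T_M$.
\end{itemize}
\end{Theorem}

\para
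So $\cL$ degenerates to a sheaf of Hodge-theoretic origin on $T^*M$, and this bounds cohomology from above. On the other hand $\cL$ can be quantized, and this bounds cohomology from below. We use the pair of bounds twice.

The first use gives the equality $e^i(b,\chi)=\dim H^i(M_b,\cP_{L,M_b}\otimes\chi)$. This is a Hodge theorem of the kind proposed by Behrend and Fantechi~\cite{BF} and proved for smooth intersections by Mladenov~\cite{Mla}. It describes the jump loci inside one fiber of $P$. The second use compares the dimensions of the jump loci themselves, and determines how they spread over $B$.

\para
Section~\ref{sec:background} states the results that we take from the literature. Theorem~\ref{cone} is proved in Section~\ref{sec:cone}, and the two bounds in Section~\ref{sec:families}. Section~\ref{sec:applications} contains the proofs of Theorems~\ref{main} and~\ref{GV} and of Corollary~\ref{FM}, followed by an application to deformations of Lagrangians.

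\section{Background on Hodge modules and quantization}\label{sec:background}

\para
We use left $\cD$-modules. Let $M$ be a projective manifold of dimension $n$, and put $\Lambda=H_1(M,\Z)/\text{torsion}$ and $\Char=\Hom(\Lambda,\C^\times)$. For a holomorphic one-form $\theta$, let $r_\theta$ be the character $\gamma\mapsto\exp(\re\int_\gamma\theta)$.

Let $\Phi$ be a graded-polarizable mixed Hodge module on $M$~\cite{Sai90}. The total associated graded $\gr^F\Phi$ of its filtered $\cD$-module is a $\Sym T_M$-module. Equivalently, it has a Higgs field $\sigma$. For a unitary character $\chi$ put
\[ \Dol(\Phi,\chi,\theta)=\bigl(\Omega_M^{n+\bullet}\otimes\gr^F\Phi\otimes\chi,\ \sigma-\theta\wedge\bigr), \]
a complex in degrees $-n,\dots,0$.

\begin{Theorem}\label{hodge}
Suppose that the perverse sheaf $\cP$ underlying $\Phi$ is defined over $\Z$.
\begin{itemize}
\item[(a)] Each set $\{\rho\in\Char:\dim H^i(M,\cP\otimes\rho)\ge m\}$ is a finite union of cosets $\{\rho:\rho|_\Gamma=a\}$, where $\Gamma\subset\Lambda$ is a primitive sub-Hodge structure and $a$ has finite order.
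\item[(b)] We have $\dim H^i(M,\Dol(\Phi,\chi,\theta))=\dim H^i(M,\cP\otimes\chi r_\theta)$.
\end{itemize}
\end{Theorem}

Part (a) is Schnell's theorem~\cite[Theorem 1.4]{Sch}, applied to the direct image of $\Phi$ on the Albanese variety.

Part (b) is an instance of the direct image theorem for mixed twistor $\cD$-modules~\cite{Moc}; the pure case is due to Sabbah~\cite{Sab}. Indeed, the Rees module of $\Phi$, tensored with the harmonic line bundle $(\chi,-\theta)$, underlies such an object. Its direct images to a point are therefore locally free in the twistor parameter $\lambda$, and one compares the fibers at $\lambda=0$ and $\lambda=1$. This gives (b) with $r_{c\theta}$ in place of $r_\theta$, for a nonzero real constant $c$. By (a) the value of $c$ is irrelevant.

\para\label{microlocal}
Let $f$ be a holomorphic function on a manifold $U$ with coordinates $y_i$, and write $f_i=\del f/\del y_i$. Assume that $f$ vanishes at all its critical points. Let $\varphi_f$ be the mixed Hodge module of vanishing cycles of $\Q^H_U[\dim U]$, including all eigenvalues of the monodromy. For $f=0$ it is $\Q^H_U[\dim U]$ itself.

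Saito's partial microlocalization is the module $\cB_f=\cO_U[h,h^{-1}]$. (His $\del_t$ is our $-h^{-1}$.) The vector field $\del/\del y_i$ acts on it by
\[ D_i=\del_i+h^{-1}f_i, \]
where $\del_i$ differentiates the coefficients. Put $F_p\cB_f=h^{-p}\cO_U[h]$. The microlocal $V$-filtration is a decreasing filtration of $\cB_f$ by $\cD_U$-submodules, locally indexed by $\frac1N\Z$, such that
\[ F_0\cB_f\subset V^0\cB_f,\qquad hV^\alpha\cB_f=V^{\alpha+1}\cB_f. \]
The filtered $\cD_U$-module $\bigoplus_{0\le\alpha<1}(\gr_V^\alpha\cB_f,F)$ underlies $\varphi_f$, up to a shift of $F$ on each summand. See~\cite[Section 2]{Sai94} and~\cite[Section 1.3]{Sai16}. These constructions commute with smooth pullback.

Let $V^\alpha\cO_U$ be the induced filtration on $\cO_U=\gr_0^F\cB_f$. Multiplication by $h^{-p}$ identifies $\gr_V^{\alpha+p}\cO_U$ with $\gr^F_p\gr_V^\alpha\cB_f$. We obtain an isomorphism
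\begin{equation}\label{local}
\gr_V\cO_U\cong\gr^F\varphi_f,
\end{equation}
under which multiplication by $f_i$ corresponds to the symbol of $D_i$. Since $V^0\cO_U=\cO_U$ and the graded pieces are coherent, the $V^\alpha\cO_U$ are coherent ideals.

\para\label{DT}
Let $W=L\cap M$ be an intersection of oriented Lagrangians. Locally $S$ can be identified with $T^*M$ so that $L$ is the graph of $df$. These functions $f$ are charts for a d-critical structure on $W$, whose canonical bundle is $K_W\cong (K_L\otimes K_M)|_{W^{\rm red}}$~\cite{Bus}. It has the square root $K_W^{1/2}=(K_L^{1/2}\otimes K_M^{1/2})|_{W^{\rm red}}$.

Each chart gives an isomorphism $K_W\cong K_M^{\otimes2}|_{W^{\rm red}}$. On the chart, $\cP_{L,M}$ is the sheaf of vanishing cycles of $f$, twisted by the $\mu_2$-torsor of square roots $K_W^{1/2}\cong K_M|_{W^{\rm red}}$ of this isomorphism. Suppose that two charts satisfy $f'\circ\delta=f$, for a local automorphism $\delta$ of $M$ that is the identity on $W$. Then their isomorphisms differ by $(\det d\delta)^2$, and the gluing map of $\cP_{L,M}$ is the one induced by $\delta$ on the vanishing cycles and on the torsors~\cite[Theorem 6.9]{BBDJS}. The sheaf $\cP_{L,M}$ is defined over $\Z$, and $\cP_{M,M}=\Q_M[n]$.

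\para\label{DQ}
The manifold $S$ has a canonical deformation quantization $\cW$, an algebroid over $\C[[\hbar]]$ that reduces to $\cO_S$~\cite{PoSc}. We use three facts about it.
\begin{itemize}
\item[(a)] An oriented Lagrangian $L$ supports a canonical coherent $\cW$-module $Q_L$ without $\hbar$-torsion, with $Q_L/\hbar\cong K_L^{1/2}$; see~\cite{DS} and also~\cite{Mla}. It can be tensored with local systems on $L$.
\item[(b)] If the supports of two coherent $\cW$-modules have compact intersection, then $\R\Hom_\cW$ between them is a perfect complex over $\C[[\hbar]]$. Its derived reduction modulo $\hbar$ is $\R\Hom_{\cO_S}$ between the derived reductions~\cite[Chapter 3]{KS}.
\item[(c)] By the theorem of Gunningham and Safronov~\cite[Theorems A and B]{GS},
\[ \R\cH om_\cW(Q_M,Q_L)[\hbar^{-1}]\cong\cP_{L,M}[-n]\otimes\C((\hbar)). \]
\end{itemize}

\para\label{minimal}
Finally we recall how minimal models describe jump loci~\cite{BW,BR}. Let $\xi$ be a coherent sheaf or a local system over a field $k$ of characteristic zero, with $\Hom(\xi,\xi)=k$, and let $G$ be a second object. Assume that the dg algebra $\cA=\R\Hom(\xi,\xi)$ and its module $\cN=\R\Hom(\xi,G)$ have finite-dimensional cohomology.

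Transfer the dg structures to $A_\infty$-operations $m_2,m_3,\dots$ on cohomology. Let $x=\sum x_j\epsilon_j$ be the universal element of $H^1(\cA)$, where $\epsilon_j$ is a basis. The formal deformation space of $\xi$ is cut out in $\operatorname{Spf}k[[x]]$ by
\[ \sum_{l\ge2}m_l(x,\dots,x)=0. \]
Over it, $\R\Hom(-,G)$ is computed by $H^*(\cN)$ with the differential
\[ d_x=\sum_{l\ge2}m_l(-,x,\dots,x). \]
Here the usual signs are absorbed into the operations. Let $\mathfrak a(\cA,\cN)\subset(x)$ be the ideal generated by the components of the first series and the entries of $d_x$. Its zero set is the locus of deformations for which no Ext group drops in dimension.

\section{Half-densities and the normal cone}\label{sec:cone}

In this section we prove Theorem~\ref{cone}. Locally it is the isomorphism~\eqref{local}. The main point is that this isomorphism does not depend on the local model, provided that functions are replaced by half-densities.

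\begin{Lemma}\label{calculus}
In the situation of~(\ref{microlocal}), let $J=(f_1,f_2,\dots)$ and $V^\alpha=V^\alpha\cO_U$. Then
\begin{itemize}
\item[(1)] $JV^\alpha\subset V^{\alpha+1}$ and $\del_iV^\alpha\subset V^{\alpha-1}$;
\item[(2)] away from the critical locus, $V^\alpha=\cO_U$ for all $\alpha$;
\item[(3)] locally on $U$, $JV^\alpha=V^{\alpha+1}$ for $\alpha\gg0$.
\end{itemize}
\end{Lemma}

\begin{proof}
The operators $hD_i$ and $\del_i=D_i-h^{-1}f_i$ preserve $F_0\cB_f$ and commute with $h$. They send $V^\alpha\cB_f$ into $V^{\alpha+1}\cB_f$ and $V^{\alpha-1}\cB_f$, respectively. On $\gr^F_0$ they act as $f_i$ and $\del_i$. This proves (1), and (2) follows.

The module~\eqref{local} is locally finitely generated over $\Sym T_U$. Hence $V^{\alpha+1}\subset JV^\alpha+V^{>\alpha+1}$ for all large $\alpha$. Iterating, we get
\[ V^{\alpha+1}\subset JV^\alpha+V^\beta\qquad\text{for every }\beta. \]
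Let $y$ be a critical point. By A'Campo's theorem~\cite{ACa}, $y$ lies in the support of $\varphi_f$. So $V^c_y\subset\mathfrak m_y$ for some $c$. The second inclusion in (1) then gives $V_y^{c+l}\subset\mathfrak m_y^{l+1}$ for all $l\ge0$. Now Krull's intersection theorem proves (3) at $y$. At all other points (3) follows from (2).
\end{proof}

\para
A \emph{chart} at a point $w\in W=L\cap M$ will consist of two pieces of data. The first is a symplectic identification of a neighborhood of $w$ with an open set in $T^*M$, equal to the identity on $M$, under which $L$ is the graph of $df$ with $f(w)=0$. Write $q:L\to M$ for the projection. The second is an isomorphism $\varepsilon:q^*K_M^{1/2}\to K_L^{1/2}$ whose square is the pullback of forms.

Charts exist by the Darboux--Weinstein theorem. We shrink them so that $f$ vanishes at all points of $W$. Through $q$ and $\varepsilon$, a chart gives a filtration $V$ of $\cL$ near $w$. The ideal $I$ acts as $J$, so~\eqref{local} becomes an isomorphism of $\Sym T_M$-modules
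\[ \iota:\gr^F\varphi_f\otimes K_M^{1/2}\xrightarrow{\ \sim\ }\gr_V\cL. \]

\begin{Proposition}\label{compare}
Two charts at $w$, with functions $f^0$ and $f^1$, define the same filtration on $\cL$ near $w$. There is a unique isomorphism of mixed Hodge modules $\varphi_{f^0}\cong\varphi_{f^1}$ near $w$ that is compatible with the two maps $\iota$. On perverse sheaves it is the gluing map of $\cP_{L,M}$.
\end{Proposition}

\begin{proof}
Morphisms of mixed Hodge modules are strict for $F$, so they are determined by their action on $\gr^F$. This proves uniqueness. For existence we join the two charts by a family.

\emph{Step 1: the family.} Let $(y,\eta)$ be Darboux coordinates on $T^*M$. The charts differ by a germ of symplectomorphism $\psi$ that fixes the zero section pointwise. It has a generating function $y\cdot\eta'+G(y,\eta')$, with $G$ vanishing to second order along $\eta'=0$. Replacing $G$ by $\tau G$ gives germs $\psi_\tau$, for $\tau\in\C$, that fix the zero section pointwise.

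The Lagrangian $\psi_\tau(L)$ is a graph near $w$ unless $\tau$ is a root of a certain polynomial, which is nonzero at $0$ and $1$. Choose a simply connected domain $T\ni0,1$ avoiding the roots. We get a family of charts $(f^\tau,q_\tau,\varepsilon_\tau)$, where $\varepsilon_\tau$ is continued from the first chart. At $\tau=1$ it gives the second chart up to the sign of $\varepsilon$. Changing that sign multiplies $\iota$ by $-1$, and it changes the trivialization in Step 4 by the same sign. We may therefore assume that the signs agree.

We work near $\{w\}\times T$ in $M\times T$, with the function $f(y,\tau)=f^\tau(y)$. Subscripts denote derivatives in $y$. The ideal $J=(f_1,\dots,f_n)$ defines $W\times T$.

The family $\psi_\tau$ is generated by a time-dependent Hamiltonian $H=\sum a_{ij}\eta_i\eta_j$, with holomorphic coefficients $a_{ij}=a_{ji}$. From now on these coefficients are evaluated at $\eta=d_yf$. The Hamilton--Jacobi equation is
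\begin{equation}\label{HJ}
\del_\tau f=-\sum a_{ij}f_if_j .
\end{equation}
In particular $J$ is the full Jacobian ideal of $f$. The projections $q_\tau$ move along the vector field $X=\sum(\del H/\del\eta_j)\,\del_j$, and
\[ X=2Y+Y',\qquad\text{where }\ Y=\sum a_{ij}f_i\,\del_j\ \text{ and }\ Y'\in J^2\cdot T_M. \]

\emph{Step 2: the isomorphism.} Equation~\eqref{HJ} says that $(\del_\tau+Y)f=0$. So the flow $\delta_\tau$ of $Y$ satisfies $f^\tau\circ\delta_\tau=f^0$, and it is the identity on $W$. It identifies $f$ with a function that is constant in $\tau$. Consequently $\cB_f$, with both its filtrations, restricts on each slice to $\cB_{f^\tau}$.

The flow also gives an isomorphism
\[ \varphi_f\cong\varphi_{f^0}\boxtimes\Q^H_T[1]. \]
Here we use that it is the identity on the support, and that a mixed Hodge module on a reduced analytic space does not depend on the embedding of that space~\cite{Sai90}. It follows that $D_\tau$ preserves the Hodge filtration of $\varphi_f$. Parallel transport for $D_\tau$ is the isomorphism of mixed Hodge modules $\varphi_{f^0}\cong\varphi_{f^1}$ induced by $\delta_1$.

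\emph{Step 3: compatibility with $\iota$.} Write a section of $\cL\boxtimes\cO_T$ as $\varepsilon_\tau q_\tau^*(g\sqrt{dy})$. Differentiation with respect to $\tau$ then acts on $g$ by
\[ \nabla=\del_\tau+X+\tfrac12\dv X. \]
We claim that $\nabla$ preserves each $V^\alpha\cO_{M\times T}$, and that it induces $D_\tau$ on $\gr_V\cO_{M\times T}\cong\gr^F\varphi_f$.

Consider the operator
\[ \Theta=D_\tau+h\sum a_{ij}D_iD_j \]
on $\cB_f$. Its second term raises $V$ by one. So $\Theta$ preserves $V$, and acts as $D_\tau$ on $\gr_V\cB_f$. When we expand $\Theta$, the terms in $h^{-1}$ cancel by~\eqref{HJ}, and we are left with
\[ \Theta=\Theta_0+h\sum a_{ij}\del_i\del_j,\qquad \Theta_0=\del_\tau+2Y+\sum a_{ij}f_{ij}. \]
Thus $\Theta$ preserves $F$ and acts as $\Theta_0$ on $\gr^F_0\cB_f$. This proves the claim with $\Theta_0$ in place of $\nabla$.

Now $\dv Y'\in J$, and $\dv Y\equiv\sum a_{ij}f_{ij}$ modulo $J$. Hence $\nabla-\Theta_0$ is the sum of $Y'$ and a function in $J$. By Lemma~\ref{calculus}(1), both send $V^\alpha$ into $V^{\alpha+1}$. The claim follows.

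A coherent subsheaf of $\cL\boxtimes\cO_T$ that is stable under $\del/\del\tau$ is constant along $T$. So the germ at $w$ of $V^\alpha\cL$ does not depend on $\tau$. A germ of section of $V^\alpha\cL$ gives a family of classes in $\gr^F\varphi_{f^\tau}$, and by the claim this family is horizontal. Hence parallel transport is compatible with $\iota$ at $w$. By Lemma~\ref{calculus}(3) only finitely many $\alpha$ matter, so both conclusions hold on a neighborhood of $w$.

\emph{Step 4: orientations.} Along $W$ we have $\dv X=2\dv Y$. Therefore
\[ \det d(q_\tau q_0^{-1})=(\det d\delta_\tau)^2\qquad\text{on }W^{\rm red}. \]
This says that the isomorphisms $K_W\cong K_M^{\otimes 2}\cong K_L\otimes K_M$ on $W^{\rm red}$, the second of which is $q^*\otimes\mathrm{id}$, are independent of the chart. Since $W$ is compact, any other such isomorphism differs from this one by a locally constant function, and so defines an isomorphic orientation.

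With this identification, $\varepsilon^{-1}\otimes\mathrm{id}$ trivializes the $\mu_2$-torsor of~(\ref{DT}). By continuity in $\tau$, the map $\delta_\tau$ carries the trivialization given by $\varepsilon_0$ to the one given by $\varepsilon_\tau$. In these trivializations the gluing map of $\cP_{L,M}$ is therefore the isomorphism of Step 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cone}]
The local filtrations glue by Proposition~\ref{compare}. They extend by the trivial filtration away from $W$, by Lemma~\ref{calculus}(2). Compactness of $W$ gives a common denominator $N$ and a common bound in Lemma~\ref{calculus}(3). This proves (1).

By uniqueness, the isomorphisms of Proposition~\ref{compare} satisfy the cocycle condition. Up to sign they are induced by isomorphisms of pairs $(U,f)$. They therefore preserve the monodromy and the canonical polarizations of the weight-graded pieces. So the $\varphi_f$ glue to a graded-polarizable mixed Hodge module $\Phi$ with perverse sheaf $\cP_{L,M}$, and the maps $\iota$ glue to the isomorphism in (2).
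\end{proof}

\section{Derived intersections in families}\label{sec:families}

We return to the setting of~(\ref{setup}). Throughout this section we fix $p=(b,\chi)\in P$, and write $M=M_b$ and $\cP=\cP_{L,M}$. We begin with the upper bound.

\begin{Proposition}\label{upper}
Let $p(t)=(b(t),\chi(t))$ be a holomorphic arc in $P$ with $p(0)=p$, and let $\theta=b'(0)\in H^0(M,\Omega^1_M)$. Then for all small $t\neq0$,
\[ e^i(p(t))\le\dim H^i(M,\cP\otimes\chi r_\theta). \]
\end{Proposition}

\begin{proof}
Let $\widetilde S\to\C$ be the deformation to the normal cone of $M$, pulled back along $t=s^N$. It is smooth over the $s$-line. Its fibers are $S$ for $s\ne0$ and $T^*M$ for $s=0$. By Theorem~\ref{cone}(1), the Rees module
\[ \bigoplus_{l\in\Z}V^{l/N}\,s^{-l} \]
is coherent over $\cO_S[s,Is^{-N}]$, and it has no $s$-torsion. So it defines a coherent sheaf $\cR$ on $\widetilde S$, flat over $\C$. The fibers of $\cR$ are $\cL$ for $s\neq0$ and $\gr^F\Phi\otimes K_M^{1/2}$ for $s=0$.

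In local coordinates with $M=\{\eta=0\}$, the submanifold $M_{b(t)}$ has equations $\eta=t\theta+O(t^2)$. The coordinates on $\widetilde S$ are $(y,\eta/t,s)$. Hence the $M_{b(s^N)}$ extend to a smooth proper family of submanifolds of the fibers of $\widetilde S$, whose member at $s=0$ is the graph of $\theta$. The line bundles $\xi_{p(s^N)}$ form a line bundle $\tilde\xi$ on this family.

The direct image of $\R\cH om(\tilde\xi,\cR)$ is a perfect complex on a disc, and its formation commutes with derived base change. For $s\ne0$ its fiber is $\R\Hom_S(\xi_{p(s^N)},\cL)$. The Koszul resolution of the graph of $\theta$ identifies the fiber at $s=0$ with
\[ \R\Gamma(M,\Dol(\Phi,\chi,\theta))[-n]. \]
The result follows from semicontinuity and Theorem~\ref{hodge}(b).
\end{proof}

\para
For the lower bound put $Q=Q_M\otimes\chi^{-1}$, which is a quantization of $\xi_p$. Consider the dg algebra and module
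\[ \cA=\R\Hom_\cW(Q,Q),\qquad\cN=\R\Hom_\cW(Q,Q_L) \]
over $\C[[\hbar]]$, and let $k=\C((\hbar))$.

By~(\ref{DQ})(a) and (b), this pair reduces modulo $\hbar$ to
\begin{equation}\label{special}
\bigl(\R\Hom_S(\xi_p,\xi_p),\ \R\Hom_S(\xi_p,\cL)\bigr).
\end{equation}
By~(\ref{DQ})(c), the unit map $k_M\to\R\cH om_\cW(Q,Q)[\hbar^{-1}]$ is a quasi-isomorphism. So after inverting $\hbar$ the pair becomes
\begin{equation}\label{generic}
\bigl(\R\Gamma(M,k),\ \R\Gamma(M,\cP\otimes\chi\otimes k)[-n]\bigr),
\end{equation}
with the module structure given by cup product.

\begin{Proposition}\label{fiber}
We have $e^i(p)=\dim H^i(M,\cP\otimes\chi)$ for all $i$. Moreover, $H^*(\cA)$ and $H^*(\cN)$ are free $\C[[\hbar]]$-modules.
\end{Proposition}

\begin{proof}
Semicontinuity for the perfect complex $\cN$ gives $e^i(p)\ge\dim H^i(M,\cP\otimes\chi)$. Proposition~\ref{upper}, applied to the constant arc, gives the opposite inequality. Thus the special and generic fibers of $\cN$ have cohomology of the same dimension, and so $H^*(\cN)$ is free. The statement about $\cA$ is the case $L=M$, $\chi=1$.
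\end{proof}

\para
For a sequence of integers $\mm=(m_i)$ put
\[ \Sigma_\mm=\bigcap_i\Sigma^i_{m_i}\subset P,\qquad \Xi_\mm(b)=\{\rho\in\Char:\ \dim H^i(M,\cP\otimes\rho)\ge m_i\ \text{ for all }i\}. \]
By Proposition~\ref{fiber}, the fiber of $\Sigma_\mm$ over $b$ is the set of unitary characters in $\Xi_\mm(b)$. This fiber has only half the dimension of $\Xi_\mm(b)$. The next result shows that $\Sigma_\mm$ makes up the difference in the directions of $B$.

\begin{Proposition}\label{lower}
Let $m_i=e^i(p)$ for all $i$. Then $\dim_p\Sigma_\mm\ge\dim_\chi\Xi_\mm(b)$.
\end{Proposition}

\begin{proof}
Since $H^*(\cA)$ and $H^*(\cN)$ are free, homotopy transfer can be carried out over $\C[[\hbar]]$. The resulting minimal model specializes to minimal models of both~\eqref{special} and~\eqref{generic}. The formulas of~(\ref{minimal}) define an ideal $\mathfrak a\subset(x)$ in $\C[[\hbar,x]]$. Put $R=\C[[\hbar,x]]/\mathfrak a$.

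We first identify the special fiber. The exact sequence
\[ 0\to H^1(M,\cO_M)\to\Ext^1_S(\xi_p,\xi_p)\to H^0(M,N_{M/S}) \]
and the completeness of the family show that $T_pP\to\Ext^1_S(\xi_p,\xi_p)$ is bijective. As $P$ is smooth, its completion at $p$ is the formal deformation space of $\xi_p$. By~(\ref{minimal}),
\[ \dim R/\hbar R=\dim_p\Sigma_\mm. \]

Next let $\mathfrak p=(x)\subset R$, so that $R/\mathfrak p=\C[[\hbar]]$. The completion of $R_{\mathfrak p}$ is $k[[x]]/\mathfrak a$. The pair~\eqref{generic} is the base change to $k$ of the pair that governs the groups $H^*(M,\cP\otimes\rho)$ for $\rho$ near $\chi$. By~(\ref{minimal}) again,
\[ \dim R_{\mathfrak p}=\dim_\chi\Xi_\mm(b). \]
Finally $\dim R\ge\dim R_{\mathfrak p}+1$ and $\dim R/\hbar R\ge\dim R-1$, which proves the inequality.
\end{proof}

\section{Applications to integrable systems}\label{sec:applications}

\noindent{\bf\large Linearity of the jump loci}
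\medskip

\noindent
Let $g=\dim B$, so that $\dim P=\rk\Lambda=2g$. Theorem~\ref{main} is local on $B$, so we take $B$ to be a ball. Then $P=B\times\Hom(\Lambda,U(1))$ as a real analytic manifold. The map $\theta\mapsto[\re\theta]$ is an isomorphism from $H^0(M_b,\Omega^1)$ to $H^1(M_b,\mathbb R)$. Hence the functions $\re z_\gamma$, for $\gamma$ in a basis of $\Lambda$, are local real coordinates on $B$.

\begin{Lemma}\label{tangent}
Let $Z$ be an irreducible component of $\Sigma^i_m$. For every point $p=(b,\chi)$ in a dense open subset of the smooth locus of $Z$, there is a primitive sublattice $\Gamma\subset\Lambda$ such that
\begin{itemize}
\item[(1)] $\chi|_\Gamma$ has finite order;
\item[(2)] $dz_\gamma$ vanishes on $T_pZ$ for all $\gamma\in\Gamma$;
\item[(3)] $\rk\Gamma=\codim Z$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $m_j$ be the generic value of $e^j$ on $Z$. Then $Z\subset\Sigma_\mm\subset\Sigma^i_m$, so $Z$ is a component of $\Sigma_\mm$. Take $p\in Z$ such that $e^j(p)=m_j$ for all $j$, the reduced space $\Sigma_\mm$ is smooth at $p$, and $Z\to B$ has constant rank $r$ near $p$. The fiber of $\Sigma_\mm$ over $b$ is then smooth at $\chi$, of some dimension $d$, and $\dim Z=r+d$.

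The class of sets described in Theorem~\ref{hodge}(a) is closed under finite intersections, so it contains $\Xi_\mm(b)$. The unitary part of each component of $\Xi_\mm(b)$ is Zariski dense in it, and is a translate of an abelian subvariety of $\Pic^0(M_b)$. By Proposition~\ref{fiber}, these translates are the components of the fiber of $\Sigma_\mm$ over $b$.

That fiber is smooth at $\chi$. So exactly one component $\{\rho|_\Gamma=a\}$ of $\Xi_\mm(b)$ passes through $\chi$, and
\[ 2g-\rk\Gamma=\dim_\chi\Xi_\mm(b)=2d. \]
Statement (1) holds for this $\Gamma$.

Let $\theta$ lie in the image of $T_pZ\to T_bB$. Proposition~\ref{upper}, applied to an arc in $Z$, shows that $\chi r_\theta\in\Xi_\mm(b)$. If $\theta$ is small, this character lies on the unique component through $\chi$. Therefore $\re\int_\gamma\theta=0$ for all $\gamma\in\Gamma$. The image of $T_pZ$ is a complex vector space, so in fact $\int_\gamma\theta=0$. This proves (2).

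Since $\Gamma$ is a sub-Hodge structure, the holomorphic one-forms that annihilate it form a space of dimension $d$. Hence $r\le d$. On the other hand, Proposition~\ref{lower} gives $r+d\ge2d$. So $\dim Z=2d$, which is (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Z$ be an irreducible component of $\Sigma^i_m$. There are countably many pairs $(\Gamma,a)$ with $\Gamma$ primitive of rank $\codim Z$ and $a$ of finite order. For each pair, the conditions
\[ \chi|_\Gamma=a,\qquad dz_\gamma|_{T_pZ}=0\quad(\gamma\in\Gamma) \]
define a closed subset of the smooth locus of $Z$. By Lemma~\ref{tangent} and Baire's theorem, one of these subsets has nonempty interior. The smooth locus of $Z$ is connected. By analytic continuation there are therefore constants $c_\gamma$ such that $Z$ is contained in
\[ \widehat Y=\{(b,\chi):\ \re z_\gamma(b)=c_\gamma\ \text{ and }\ \chi(\gamma)=a(\gamma)\ \text{ for all }\gamma\in\Gamma\}. \]

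The set $\widehat Y$ is a closed real analytic submanifold of real codimension $2\rk\Gamma$. This is also the real codimension of $Z$. Let $Y$ be the connected component of $\widehat Y$ that contains $Z$. Its tangent spaces are complex on a nonempty open set, and hence everywhere. So $Y$ is a connected complex submanifold of the same dimension as $Z$, and $Z=Y$.

Because $\Gamma$ is primitive, the unitary characters with $\chi|_\Gamma=a$ form a connected coset, which contains a character of finite order. Thus $Z$ is the product of this coset with a connected component $B_Z$ of the manifold $\{\re z_\gamma=c_\gamma,\ \gamma\in\Gamma\}\subset B$.

Since $Z$ is complex, so are $B_Z$ and the fibers of $Z\to B_Z$. Hence $B_Z$ has complex codimension $\frac12\rk\Gamma$, and $Z$ is a torsion translate of a family of abelian subvarieties over it. For $\gamma\in\Gamma$, the holomorphic function $z_\gamma$ has constant real part on $B_Z$, so it is constant there.

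The map $P\to B$ is proper. Over a small neighborhood of $b_0$ we therefore see only finitely many components $Z$, and each of them has $b_0\in B_Z$. For such a component the constants vanish, and after shrinking the neighborhood it coincides with $Y(\Gamma,a)$. The description by $\widehat Y$ also proves the assertion made in~(\ref{hk}).
\end{proof}

\bigskip
\noindent{\bf\large Generic vanishing and the Fourier--Mukai transform}
\medskip

\noindent
The following statement contains Theorem~\ref{GV}, and applies to every complete family.

\begin{Theorem}\label{GVgeneral}
Let $\kappa=\dim(\cM\times_SL)-\dim B$. Then $\codim\Sigma^i_1\ge2(|i|-\kappa)$ for all $i$.

For a smooth projective Lagrangian fibration $\pi$ we have $\kappa=0$. If moreover $\pi$ is generically finite on every component of $L$, then $\codim\Sigma^i_1\ge2|i|+2$ for $i\ne0$.
\end{Theorem}

\begin{proof}
A perverse sheaf on a projective variety of dimension $l$ has cohomology only in degrees $-l,\dots,l$. So Proposition~\ref{fiber} gives the implication
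\begin{equation}\label{dim}
e^i(b,\chi)\ne0\quad\Longrightarrow\quad\dim(M_b\cap L)\ge|i|.
\end{equation}
Let $Z$ be a component of $\Sigma^i_1$, with image $B_Z$. By~\eqref{dim}, the preimage of $B_Z$ in $\cM\times_SL$ has dimension at least $\dim B_Z+|i|$. Hence $\codim B_Z\ge|i|-\kappa$. By Theorem~\ref{main} we have $\codim Z=2\codim B_Z$, and the first claim follows.

For a fibration, $\cM\times_SL=L$ has dimension $n=\dim B$. In the generically finite case, the positive-dimensional components of the fibers of $L\to B$ lie in a nowhere dense analytic subset of $L$. For $i\neq0$ this gives $\dim B_Z+|i|\le n-1$, and so $\codim Z\ge 2|i|+2$.
\end{proof}

\para
\textbf{Remark.}
Both bounds of Theorem~\ref{GV} are attained. If $L$ is a fiber of $\pi$, then $\Sigma^n_1$ is a point. For the second bound, let $C$ be a smooth curve of genus at least two in an abelian surface $A$. Take its conormal bundle $L\subset T^*A$, oriented by the pullback of $K_C$. Then $\Sigma^1_1$ is the finite set of rank one Higgs bundles that become trivial on $C$, which has codimension four.

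\begin{proof}[Proof of Corollary~\ref{FM}]
The fibers of $\pi$ have trivial normal bundle. By base change, the derived fiber of $E$ at $p\in P$ is therefore $\R\Hom_S(\xi_p,\cL)[n]$. This gives (2). It also shows that $\cH^i(E)$ is supported in $\Sigma^i_1$ and that $\cH^i(E^\vee)$ is supported in $\Sigma^{-i}_1$. So (1) follows from Theorem~\ref{GV}.

In the situation of (3), $E$ is a vector bundle outside $\bigcup_{i\ne0}\Sigma^i_1$, a set of codimension at least four. Let $j:P^\circ\to P$ be the preimage of the open set over which $L$ is finite. Its complement has codimension at least two, and $j^*E$ is a vector bundle. At a point of the scheme $P$ of codimension $c\ge2$, the derived fiber of $E$ lies in degrees $|i|\le c/2-1$.

Let $E'$ be any perfect complex with this last property. At such a point the fiber of $\R\cH om(E',E)$ lies in degrees $\ge2-c$. Its local cohomology there vanishes in degrees less than two. It follows that
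\[ \Hom(E',E)=\Hom(j^*E',j^*E), \]
and the same holds over every open subset of $P$.

Take $E'=\cO_P$. Since $E$ has no cohomology sheaves in negative degrees, we get $\cH^0(E)=j_*j^*E$, which is reflexive. For general $E'$ the argument applies to morphisms in both directions and to endomorphisms. So any isomorphism $j^*E'\cong j^*E$ extends to $P$. Thus $E$ is the unique extension of $j^*E$ that satisfies these bounds.
\end{proof}

\bigskip
\noindent{\bf\large Deformations of Lagrangians}
\medskip

\noindent
The case $L=M$ of Theorem~\ref{main} has a consequence that does not mention Ext groups.

\begin{Corollary}\label{deform}
Let $M$ be a connected projective oriented Lagrangian in a quasi-projective symplectic manifold. Let $A$ be an irreducible component of
\[ \{\chi\in\Pic^0(M):\ H^l(M,\chi)\neq0\}, \]
where $\chi$ is viewed as a unitary local system. Then the deformation space of $M$ contains a smooth germ of dimension $\dim A$ along which $A$ remains a translate of an abelian subvariety. Every Lagrangian in this germ meets $M$ in a set of dimension at least $|l-n|$.
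\end{Corollary}

\begin{proof}
By Proposition~\ref{fiber}, $A$ is a component of the fiber of $\Sigma^{l-n}_1$ over $[M]$. So it is the fiber of one of the manifolds $Y(\Gamma,a)$ of Theorem~\ref{main}. The image of this manifold in $B$ has dimension $\dim A$. The last assertion follows from~\eqref{dim}.
\end{proof}

For example, suppose that $M$ maps onto a curve of genus $g'\ge2$. Then $H^1(M,\chi)\ne0$ for every $\chi$ pulled back from the curve. Whatever the ambient manifold may be, $M$ therefore moves in a family of dimension at least $g'$ whose members all meet $M$ along a divisor.

\para
\textbf{Remark.}
We may also let both Lagrangians vary. Given two complete families in $S$, apply Theorem~\ref{main} to their product in $(S,\omega)\times(S,-\omega)$, with the diagonal as the fixed Lagrangian, oriented by its structure sheaf. The derived dual of $\xi_{(b,\chi)}$ is $\xi_{(b,\chi^{-1})}[-n]$. So the groups $\Ext^*_S(\xi_p,\xi_{p'})$ jump along linear hyperk\"ahler subvarieties of the product of the two Donagi--Markman systems.

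\end{document}
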